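# Rota's unimodality conjecture fails for graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rota conjectured in 1970 that the numbers $W_k$ of rank-$k$ flats of a matroid form a unimodal sequence. Counterexamples were found in 2026, but they are not graphic. We show that the conjecture fails for graphs, and hence over every field. It fails even for bipartite graphs of large girth, and in a strong sense. Every finite order pattern occurs among consecutive $W_k$, every positive number of peaks occurs, and the rescaled sequence can approximate any nonnegative continuous function of compact support.

## 1. Introduction

Let $G=(V,E)$ be a finite simple graph. The *rank* $r(F)$ of $F\subseteq E$ is $|V|$ minus the number of components of $(V,F)$. We write $r=r(E)$. The set $F$ is a *flat* if it contains every edge whose ends are joined by a path in $F$.

The *Whitney number of the second kind* $W_k=W_k(G)$ counts flats of rank $k$. Equivalently, it counts partitions of $V$ into $|V|-k$ blocks that induce connected subgraphs. Put $W_G(t)=\sum_k W_kt^k$, with $W_k=0$ outside $[0,r]$. A *peak* is a maximal run of equal consecutive terms that exceed both neighbouring terms. Thus unimodality means having exactly one peak.

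### Previous results

Rota [15] conjectured that $(W_k)$ is unimodal for every matroid, and Mason [14] that it is log-concave. The main known results are these.

- Both conjectures hold for complete graphs (Harper [10], Lieb [13]).
- One has $W_k\le W_j$ whenever $k\le j\le r-k$, so the first half of the sequence is nondecreasing. This is due to Huh and Wang [11] for representable matroids, and to Braden, Huh, Matherne, Proudfoot and Wang [3] in general.
- One has $W_2^2\ge W_1W_3$. This is due to Stonesifer [17] for graphs, and to Dong, Liu and Mao [6] in general.
- Larson [12] disproved Mason's conjecture with a graph of rank $76$ for which $W_{74}^2<W_{73}W_{75}$.
- Divoux, Lowen and Wang [5] disproved Rota's conjecture. Divoux, Larson, Lowen and Wang [4] constructed, for each $m$, a matroid with exactly $m$ peaks.

The papers [4, 5] turn a failure of log-concavity into a failure of unimodality by applying Whittle's $q$-lift for a large prime $q$. The smallest example in [4] uses $q=59$. A $q$-lift has lines with $q+1$ points, so these examples are not graphic, or even binary. To my knowledge, Rota's conjecture has remained open for graphs.

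### New results

Fix any integer $g$, and let $\mathcal G$ be the class of connected bipartite graphs of girth at least $g$.

**Theorem A.** For every $m\ge1$ and every permutation $\pi$ of $\{0,\dots,m\}$, there are $G\in\mathcal G$ and an index $k$ such that
$$W_{k+\pi(0)}<W_{k+\pi(1)}<\dots<W_{k+\pi(m)}.$$
There are such graphs of arbitrarily large rank $r$, with $k=r/2+O(\sqrt r\,\log^{10}r)$.

So the monotonicity that holds up to $r/2$ can give way to any pattern shortly afterwards.

**Theorem B.**

(a) For every $m\ge1$, some $G\in\mathcal G$ has exactly $m$ peaks.

(b) Let $\psi:\mathbb R\to[0,\infty)$ be continuous with compact support, and let $\varepsilon>0$. There are $G\in\mathcal G$ and real numbers $c$, $\alpha>0$ and $S>1/\varepsilon$ such that
$$\left|\alpha W_k-\psi\left(\frac{k-c}{S}\right)\right|<\varepsilon\qquad\text{for all }k\in\mathbb Z.$$

**Theorem C.** There are graphs in $\mathcal G$ of arbitrarily large rank $r$ with at least $\sqrt r/\log^{11}r$ peaks.

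**Theorem D.** For every $\varepsilon>0$, some $G\in\mathcal G$ has $W_k^2<W_{k-1}W_{k+1}$ at an index $k<\varepsilon r$.

The graphic failures of log-concavity in [4, 12], by contrast, lie near the top rank. As far as I know, Theorems A and B(b) are new even for arbitrary matroids. Graphic matroids are representable over every field, so all four theorems also give regular, binary and real-representable examples.

### Method and credit

Grujić, Pešović and Stojadinović [9] weight each positive lattice point $\omega$ by $q^d$, where $d$ is the dimension of the face of a generalized permutohedron on which $\omega$ is maximized. They recover face numbers by evaluating the principal specialization at $-1$. For graphical zonotopes, the same specialization counts flats at infinity, and we write one count in Section 2 in this notation.

The count of flats factors over attached paths. This lets us simulate the independence polynomial of any graph by a Whitney polynomial, up to an explicit factor that blurs the coefficients. We keep the blur small by making the simulated graph sparse.

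Several ingredients have precedents.

- Bundles of parallel paths are used by Sokal [16] and Larson [12].
- Abdolazimi, Lindberg and Oveis Gharan [1] encode independent sets by edges to an apex, for broken-circuit complexes.
- Alavi, Malde, Schwenk and Erdős [2] use joins of unions of cliques to realize order patterns in independence polynomials.
- The two-phase behaviour of independent sets in sparse random bipartite graphs is used by Dyer, Frieze and Jerrum [7].

**Notation.** Fix an even integer $\ell\ge\max(2,g)$. Implied constants may depend on $\ell$ and on other data declared fixed. We write $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial $P$. The independence polynomial of a graph $H$ is $I_H(t)=\sum_St^{|S|}$, summed over independent vertex sets $S$. Gluing two graphs at one vertex multiplies their polynomials $W_G$.

## 2. From the weighted enumerator to independent sets

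The graphical zonotope of $G$ is $\sum_{uv\in E}[e_u,e_v]$. For $\omega\in\mathbb Z_{>0}^V$, let $E(\omega)=\{uv\in E:\omega_u=\omega_v\}$ be the set of *monochromatic* edges. The face on which $\omega$ is maximized has dimension $r(E(\omega))$. So the principal specialization of the enumerator of [9] (see also [8]) is
$$\Phi_G(z,q)=\sum_{\omega\in\{1,\dots,z\}^V}q^{\,r(E(\omega))}.$$

**Lemma 1.** $W_G(t)=\lim_{z\to\infty}z^{-|V|}\,\Phi_G(z,zt)$.

*Proof.* Each $E(\omega)$ is a flat. A flat $F$ equals $E(\omega)$ exactly when $\omega$ is constant on the components of $(V,F)$ and differs on adjacent components. There are $(1+O(1/z))\,z^{|V|-r(F)}$ such $\omega$. ∎

**The construction.** Take a simple graph $H$ and positive integers $N_e$ for $e\in E(H)$. Put $M=\sum_eN_e$. Build a graph $G$ as follows.

1. Start with the vertices of $H$, but none of its edges.
2. Add a vertex $o$ and a *spoke* $ov$ for each $v\in V(H)$.
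3. For each $e=uv\in E(H)$, add $N_e$ paths of length $\ell$ from $u$ to $v$, each with its own new interior vertices. Call these paths *ears*.

Since $\ell$ is even and every cycle contains a whole ear, $G\in\mathcal G$. Its rank is $|V(H)|+(\ell-1)M$. Define
$$A(t)=(1+t)^\ell-t^\ell,\qquad \rho(t)=1-\frac{(\ell-1)t^{\ell-1}}{A(t)}.$$
For $t>0$ we have $0<\rho(t)<1$.

**Lemma 2.** Suppose that $N_e\ge N$ for all $e$. Then:

(a) $I_H(t)A(t)^M\le W_G(t)$ coefficientwise.

(b) For every real $t>0$,
$$\bigl(1-|E(H)|\,t\,\rho(t)^N\bigr)\,W_G(t)\le I_H(t)A(t)^M.$$

*Proof.* (a) Choose the spokes to an independent set of $H$, together with a proper subset of the edges of each ear. The resulting set $F$ is a forest, so $r(F)=|F|$.

Suppose that $F$ is not a flat. Then some cycle has exactly one edge outside $F$. Every ear has an edge outside $F$, so this cycle consists of one ear and two spokes of $F$. The ends of that ear are adjacent in $H$, contradicting independence. Hence all these sets are flats, and their generating function is $I_HA^M$.

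(b) Let $G^+$ be $G$ with the edges of $H$ added. Taking closure in $G^+$ is a rank-preserving injection from flats of $G$ to flats of $G^+$. Thus $W_G(t)\le W_{G^+}(t)$.

Let $\widehat H\subseteq G^+$ be the cone consisting of $H$ and the spokes. In $\Phi_{G^+}$, fix $\omega$ on $\widehat H$. An ear with $j$ monochromatic edges adds $\min(j,\ell-1)$ to the rank of $E(\omega)$. For $j=\ell$ this holds because the ends of the ear are then already joined by a monochromatic edge of $H$. So the sum over the remaining coordinates factors over the ears.

Consider an ear from $u$ to $v$ and a set of $j$ of its edges. The number of ways to colour the interior so that exactly these edges are monochromatic is:

- $(1+O(1/z))\,z^{\ell-1-j}$, for $j\le\ell-2$;
- $1$ if $\omega_u\ne\omega_v$ and $0$ otherwise, for $j=\ell-1$;
- $1$ if $\omega_u=\omega_v$ and $0$ otherwise, for $j=\ell$.

Set $q=zt$ and divide the ear's factor by $z^{\ell-1}$. The limit is $A(t)$ if $\omega_u\neq\omega_v$, and $\rho(t)A(t)$ otherwise. Lemma 1, and the count in its proof applied to $\widehat H$, give
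$$W_{G^+}(t)=A(t)^M\,\Xi,\qquad \Xi=\sum_{F\text{ flat of }\widehat H}w(F),\qquad w(F)=t^{r(F)}\prod_{e\in F\cap E(H)}\rho(t)^{N_e}.$$

The flats of $\widehat H$ that avoid $E(H)$ are exactly the sets of spokes to independent sets of $H$. Their total weight is $I_H(t)$.

Now fix $e\in E(H)$. For each flat $F\ni e$, choose a maximal forest $B\subseteq F$ containing $e$, and let $F^-$ be the closure of $B\setminus\{e\}$. Then $F^-\subseteq F\setminus\{e\}$ and $r(F^-)=r(F)-1$. Hence $w(F)\le t\rho(t)^Nw(F^-)$.

The map $F\mapsto F^-$ is injective, since $F$ is the closure of $F^-\cup\{e\}$. So the flats containing $e$ have total weight at most $t\rho(t)^N\Xi$. Summing over $e$ gives
$$\Xi-I_H(t)\le|E(H)|\,t\rho(t)^N\,\Xi.$$
This proves (b) when the bracket in (b) is nonnegative. Otherwise (b) is trivial. ∎

## 3. Adding independence polynomials with few edges

The complete join of graphs adds their independence polynomials, apart from the constant term. It has too many edges for our purpose, so we use a sparse random join.

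For an integer $n$, put $\lambda=\lceil\log_2n\rceil$. Call a list of graphs $H_1,\dots,H_p$ *$n$-admissible* if:

- $1\le p\le\lambda^2$, and some $H_j$ has an edge;
- each $H_j$ has at most $3n$ vertices, at most $3n$ edges, and at most $4^n$ independent sets.

Write $\nu=\sum_j|V(H_j)|\le3n\lambda^2$.

**Lemma 3.** For all large $n$ and every $n$-admissible list, there is a graph $H$ on $\nu$ vertices with $1\le|E(H)|\le n\lambda^8$ and
$$\Bigl\|I_H-\sum_jI_{H_j}\Bigr\|\le4^ne^{-\lambda^2/5}.$$

*Proof.* Take the disjoint union of the $H_j$. Join each pair of vertices in different parts independently with probability $\delta=\lambda^3/n$. The expected number of edges is at most $3np+\delta\nu^2/2\le5n\lambda^7$.

Call a vertex set *mixed* if it meets at least two parts. The norm in the statement equals $p-1$ plus the number of mixed independent sets of $H$.

Since $\nu+1\le2^{2\lambda}$, there are at most $(\nu+1)^{n/(2\lambda)}\le2^n$ sets of size less than $n/(2\lambda)$.

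Next let $S$ be a mixed set of size at least $n/(2\lambda)$ that is independent within each part. Let $s_j=|S\cap V(H_j)|$ and $b=|S|-\max_js_j\ge1$. The number of pairs of $S$ lying in different parts is
$$\frac12\Bigl(|S|^2-\sum_js_j^2\Bigr)\ge\frac{|S|\,b}{2}\ge\frac{nb}{4\lambda}.$$
So $S$ is independent in $H$ with probability at most $e^{-\lambda^2b/4}$. For given $b$ there are at most $p\,4^n\nu^b$ such sets. The expected number that are independent in $H$ is therefore at most
$$p\,4^n\sum_{b\ge1}\bigl(\nu e^{-\lambda^2/4}\bigr)^b\le2p\nu\,4^ne^{-\lambda^2/4}.$$

By Markov's inequality, some outcome has at most $15n\lambda^7$ edges and at most $2^n+6p\nu\,4^ne^{-\lambda^2/4}$ mixed independent sets. Since $p\nu=e^{O(\lambda)}$, the lemma follows. ∎

Let $\mu=A'(1)/A(1)$. This is the mean of the distribution on $\{0,\dots,\ell-1\}$ with generating function $A(t)/A(1)$.

**Proposition 4.** There is $\gamma>0$, depending only on $\ell$, with the following property. Let $n$ be large and put $M=n\lambda^{10}$. For every $n$-admissible list there is $G_0\in\mathcal G$, of rank $r_0=\nu+(\ell-1)M$, such that
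$$\Bigl\|W_{G_0}-A^M\sum_jI_{H_j}\Bigr\|\le e^{-\gamma\lambda^2}\,4^nA(1)^M.\tag{1}$$
Moreover, the rank $Y$ of a uniformly random flat of $G_0$ satisfies
$$\Pr\bigl(|Y-\mu M|\ge\nu+n\bigr)\le e^{-\sqrt n}.\tag{2}$$

*Proof.* Take $H$ from Lemma 3. Choose integers $N_e\ge\lambda^2$ with sum exactly $M$, and let $G_0$ be the graph constructed in Section 2.

Put $\rho_0=\max_{[1/2,2]}\rho<1$ and $\eta=2n\lambda^8\rho_0^{\lambda^2}$. For large $n$ we have $\eta\le1/2$, and Lemma 2 gives
$$I_H(t)A(t)^M\le W_{G_0}(t)\le(1+2\eta)\,I_H(t)A(t)^M\qquad(1/2\le t\le2).\tag{3}$$
The first inequality holds coefficientwise. Hence
$$\|W_{G_0}-I_HA^M\|\le2\eta\,I_H(1)A(1)^M\le2\eta(\lambda^2+1)\,4^nA(1)^M.$$
Together with Lemma 3, this proves (1) for any $0<\gamma<\min(1/5,-\log\rho_0)$.

For $|\theta|\le\log2$, inequality (3) and Hoeffding's lemma give
$$\mathbb E\,e^{\theta Y}\le2\,\frac{I_H(e^\theta)}{I_H(1)}\left(\frac{A(e^\theta)}{A(1)}\right)^M\le2\exp\left(|\theta|\nu+\theta\mu M+\frac{\theta^2\ell^2M}{8}\right).$$
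Apply Markov's inequality with $\theta=\pm4n/(\ell^2M)$. The probability in (2) is at most $4\exp(-2n/(\ell^2\lambda^{10}))$, which is at most $e^{-\sqrt n}$ for large $n$. ∎

Two features of (1) matter below. The error $e^{-\gamma\lambda^2}$ is smaller than every fixed power of $1/n$. The factor $A^M$ blurs the coefficients only on the scale $\sqrt M=o(n)$.

## 4. Counterexamples: Theorems C and D

**Lemma 5.** Let $c$ and $Q\ge1$ be integers, and let $D$ be a positive even integer. Let $X=c+DU+Z$, where $U$ is uniform on $\{0,\dots,Q-1\}$ and $Z$ is integer-valued with $\mathbb E[Z^2\mid U]\le D^2/100$. Suppose that a nonnegative sequence $(w_k)$ satisfies
$$\sum_k|w_k-\Pr(X=k)|\le\frac1{100Q}.$$
Then $(w_k)$ has at least $Q$ peaks. If $Q=2$, there are $k_1<k_2<k_3<c+2D$ with $w_{k_1}>w_{k_2}<w_{k_3}$.

*Proof.* For $u\in\frac12\mathbb Z$, let $B_u=\{k\in\mathbb Z:|k-c-Du|<D/4\}$. These windows are disjoint, nonempty and of equal size.

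For $u\in\{0,\dots,Q-1\}$, Chebyshev's inequality gives $\Pr(X\in B_u)\ge0.84/Q$. For $u\in\frac12+\mathbb Z$, it gives
$$\Pr(X\in B_u)\le\frac{2}{100Q}\sum_{i\ge0}\left(i+\frac14\right)^{-2}\le\frac{0.36}{Q}.$$

So $w$ has mass at least $0.83/Q$ on each window of the first kind, and at most $0.37/Q$ on each window of the second kind. For $u\in\{0,\dots,Q-1\}$, the maximum of $w$ on $B_u$ therefore exceeds its minimum on each of $B_{u-1/2}$ and $B_{u+1/2}$. Both claims follow. ∎

**The basic counterexample.** Let $n$ be a large multiple of $8$. Let $H_1$ consist of $n$ disjoint triangles, and $H_2$ of $2n$ isolated vertices. Then
$$I_{H_1}=(1+3t)^n,\qquad I_{H_2}=(1+t)^{2n}.$$
Each graph has exactly $4^n$ independent sets, but the mean sizes are $3n/4$ and $n$.

Let $\Gamma_n$ be the graph that Proposition 4 gives for this list. By (1), the sequence $W_k(\Gamma_n)/W_{\Gamma_n}(1)$ is within $\ell^1$-distance $O(e^{-\gamma\lambda^2})$ of the law of
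$$\mu M+\frac{3n}{4}+\frac n4\,\xi+Z.\tag{4}$$
Here $\xi$ is uniform on $\{0,1\}$, $\mathbb E[Z\mid\xi]=0$, and $\mathbb E[Z^2\mid\xi]=O(n\lambda^{10})$.

Absorb the fractional part of the constant into $Z$, and apply Lemma 5 with $Q=2$ and $D=n/4$. It shows that **the Whitney numbers of $\Gamma_n$ are not unimodal** for large $n$.

*Proof of Theorem C.* Let $h$ be large, and put $n_i=2^{h+i}h^{11}$ for $0\le i<h$. Glue the graphs $\Gamma_{n_i}$ at one common vertex. The result lies in $\mathcal G$ and has rank $r=\Theta(4^hh^{21})$.

Its normalized Whitney sequence is the convolution of those of the $\Gamma_{n_i}$. It is therefore within $\ell^1$-distance $O(he^{-\gamma h^2})=o(2^{-h})$ of the law of a sum of independent variables of the form (4).

This sum equals $c+DU+Z$, where $c$ is an integer, $D=2^hh^{11}/4$, and $U=\sum_i2^i\xi_i$ is uniform on $\{0,\dots,2^h-1\}$. Also
$$\mathbb E[Z^2\mid U]=O(4^hh^{21})=o(D^2).$$
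Lemma 5 gives at least $2^h=\Theta(\sqrt r/\log^{21/2}r)$ peaks. ∎

*Proof of Theorem D.* Fix an integer $s>2/\varepsilon$. Let $H$ be the graph that Lemma 3 gives for the list $H_1,H_2$ above. Form $H'$ by replacing each vertex of $H$ with a clique $K_s$, and each edge with a complete bipartite graph $K_{s,s}$. Then $I_{H'}(t)=I_H(st)$, and $|E(H')|\le n\lambda^9$ for large $n$.

Build $G$ from $H'$ using $M=n\lambda^{11}$ ears, at least $\lambda^2$ for each edge. Put $w_k=W_ks^{-k}/W_G(1/s)$. By Lemma 2 at $t=1/s$ and Lemma 3, the sequence $w$ is within $\ell^1$-distance $o(1)$ of the distribution with generating function proportional to
$$\bigl((1+3t)^n+(1+t)^{2n}\bigr)\,A(t/s)^M.$$

This is a law of the form (4), with conditional variance $O(n\lambda^{11})$ and a different value of $\mu$. The new $\mu$ is the mean of a $\mathrm{Bin}(\ell,1/(s+1))$ variable conditioned to be less than $\ell$. So it is at most $\ell/(s+1)$.

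Lemma 5 gives $k_1<k_2<k_3\le\ell M/(s+1)+2n$ with $w_{k_1}>w_{k_2}<w_{k_3}$. The sequence $w$ is positive on $[k_1,k_3]$, so $w_k^2<w_{k-1}w_{k+1}$ for some $k_1<k<k_3$. The same inequality then holds for $W$. Since $r\ge\ell M/2$, we have $k/r\le2/(s+1)+o(1)<\varepsilon$. ∎

## 5. Gaussian building blocks

Fix real numbers $x_1,\dots,x_s$, not necessarily distinct, and an integer $\kappa\ge1+16\max_j|x_j|$. Let $\sigma\to\infty$ through the integers, and put
$$n=\kappa\sigma,\qquad M=n\lambda^{10},\qquad L=4\sigma^2,\qquad a_j=\lfloor n/2-4x_j\sigma\rfloor.$$
Then $n/4-1\le a_j\le3n/4$.

For $0\le h\le\lambda^2$, let $J_{j,h}$ consist of $a_j$ disjoint triangles and $2(n-a_j)-h$ isolated vertices. It has at most $3n$ vertices, at most $3n$ edges, and exactly $2^{-h}4^n$ independent sets. Their mean size is
$$n-\frac{a_j}4-\frac h2=\frac{7n}8+x_j\sigma+O(\lambda^2).\tag{5}$$

Let $p_{j,h}$ be the probability distribution on $\mathbb Z$ whose generating function is proportional to $I_{J_{j,h}}(t)\,A(t)^M(1+t)^L$. Put
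$$c=\lfloor7n/8+\mu M\rfloor+L/2,\qquad T=4^nA(1)^M2^L.$$

Now choose nonnegative integers $b_{j,h}$ with $1\le\sum b_{j,h}\le\lambda^2$. The list containing $b_{j,h}$ copies of each $J_{j,h}$ is $n$-admissible. Take $G_0$ from Proposition 4, and attach $L$ pendant edges to obtain $G\in\mathcal G$. Then $W_G=(1+t)^LW_{G_0}$, so (1) gives
$$\frac{W_k(G)}{T}=\sum_{j,h}b_{j,h}\,2^{-h}p_{j,h}(k)+O(e^{-\gamma\lambda^2}),\tag{6}$$
uniformly in $k$ and in the $b_{j,h}$. Note that $p_{j,h}$, $c$ and $T$ do not depend on the $b_{j,h}$.

Since $r=L+r_0$ and $r_0=O(\sigma\lambda^{10})$, we also have
$$c=r/2+O(\sqrt r\,\log^{10}r).\tag{7}$$

Let $\varphi(x)=(2\pi)^{-1/2}e^{-x^2/2}$, and write $\Delta p(k)=p(k+1)-p(k)$.

**Lemma 6.** For each fixed $d\ge0$, uniformly in $j$, $h$ and $k\in\mathbb Z$,
$$\sigma^{d+1}\Delta^dp_{j,h}(k)=\varphi^{(d)}\left(\frac{k-c}{\sigma}-x_j\right)+o(1).$$

*Proof.* By (5), $p_{j,h}$ is the law of $c+x_j\sigma+Z+(B-L/2)$. Here $B\sim\mathrm{Bin}(L,1/2)$, the variable $Z$ is independent of $B$, and
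$$\mathbb E Z^2=O(n+M+\lambda^4)=o(\sigma^2)$$
uniformly in $j$ and $h$.

Put $y=(k-c)/\sigma-x_j$. Fourier inversion gives
$$\sigma^{d+1}\Delta^dp_{j,h}(k)=\frac1{2\pi}\int_{-\pi\sigma}^{\pi\sigma}e^{-i\tau y}\left[\bigl(\sigma(e^{-i\tau/\sigma}-1)\bigr)^d\;\mathbb E e^{i\tau Z/\sigma}\;\cos^L\frac{\tau}{2\sigma}\right]d\tau.$$

The bracket does not depend on $k$. For fixed $\tau$ it tends to $(-i\tau)^de^{-\tau^2/2}$, uniformly in $j$ and $h$. Its absolute value is at most $|\tau|^de^{-\tau^2/2}$, because $0\le\cos x\le e^{-x^2/2}$ for $|x|\le\pi/2$.

By dominated convergence, the right side differs by $o(1)$, uniformly, from
$$\frac1{2\pi}\int_{\mathbb R}e^{-i\tau y}(-i\tau)^de^{-\tau^2/2}\,d\tau=\varphi^{(d)}(y).\qquad∎$$

## 6. Every order pattern occurs: Theorem A

Choose real numbers $y_0,\dots,y_m$ with $y_{\pi(0)}<\dots<y_{\pi(m)}$. Scale them so that $|\Delta^dy_0|\le1$ for $1\le d\le m$. We will prescribe the first $m$ differences of $(W_k)$ at $k=c$, one binary digit at a time. In this section, $|\cdot|$ denotes the maximum norm on $\mathbb R^m$.

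**Step 1: choosing the centres.** Put
$$\mathbf v(x)=\bigl(\varphi'(-x),\dots,\varphi^{(m)}(-x)\bigr).$$
The function $\varphi^{(d)}/\varphi$ is a polynomial of degree $d$. So a nontrivial linear combination of $\varphi',\dots,\varphi^{(m)}$ is not identically zero. It has integral zero, and therefore takes both signs.

Hence the vectors $\mathbf v(x)$ lie in no closed half-space through the origin, and the convex cone they generate is $\mathbb R^m$. Fix $x_1,\dots,x_s$ so that each standard basis vector and its negative are nonnegative combinations of the vectors $\mathbf v_j=\mathbf v(x_j)$.

Put $R=2\bigl(1+\sum_j|\mathbf v_j|\bigr)$. There is a constant $K$ such that every $\mathbf w$ with $|\mathbf w|\le R$ can be written as
$$\mathbf w=\sum_j\alpha_j\mathbf v_j,\qquad0\le\alpha_j\le K.\tag{8}$$

Use these $x_j$ in Section 5, and define
$$\mathbf v_{j,h}=\bigl(\sigma^{d+1}\Delta^dp_{j,h}(c)\bigr)_{d=1}^m.$$
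By Lemma 6, for large $\sigma$ we have $|\mathbf v_{j,h}-\mathbf v_j|\le1/(s(K+1))$ for all $j$ and $h$.

**Step 2: choosing the multiplicities.** Start with
$$\mathbf w_0=\bigl(\sigma^{d-m}\Delta^dy_0\bigr)_{d=1}^m,$$
so that $|\mathbf w_0|\le R$. Given $\mathbf w_h$ with $|\mathbf w_h|\le R$, write it as in (8) and set
$$b_{j,h}=\lfloor\alpha_j\rfloor+1,\qquad\mathbf w_{h+1}=2\Bigl(\mathbf w_h-\sum_jb_{j,h}\mathbf v_{j,h}\Bigr).$$
Then
$$|\mathbf w_{h+1}|\le2\Bigl(\sum_j|\mathbf v_j|+\sum_jb_{j,h}\,|\mathbf v_j-\mathbf v_{j,h}|\Bigr)\le R,$$
so the process can continue.

Run it for $0\le h<h_0=(m+1)\lambda$, and set all later $b_{j,h}$ to zero. For large $\sigma$ we have $h_0\le\lambda^2$ and $1\le\sum b_{j,h}\le s(K+1)h_0\le\lambda^2$, as Section 5 requires. Telescoping, and using $2^\lambda\ge\sigma$, we get
$$\sum_{j,h}b_{j,h}\,2^{-h}\mathbf v_{j,h}=\mathbf w_0-2^{-h_0}\mathbf w_{h_0}=\mathbf w_0+O(\sigma^{-m-1}).\tag{9}$$

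**Step 3: reading off the pattern.** Let $G$ be the graph for these multiplicities. The error in (6) is smaller than every fixed power of $1/\sigma$. So (6) and (9) give, for $1\le d\le m$,
$$\frac{\sigma^{d+1}}{T}\,\Delta^dW_c=\sigma^{d-m}\Delta^dy_0+O(\sigma^{-m-1}).$$
Thus $\sigma^{m+1}T^{-1}\Delta^dW_c=\Delta^dy_0+o(1)$. Newton's formula $W_{c+j}-W_c=\sum_{d=1}^j\binom jd\Delta^dW_c$ now yields
$$\frac{\sigma^{m+1}}{T}\,(W_{c+j}-W_c)=y_j-y_0+o(1)\qquad(0\le j\le m).$$

For large $\sigma$, the numbers $W_c,\dots,W_{c+m}$ are therefore in the same strict order as $y_0,\dots,y_m$. The location of $k=c$ is given by (7). ∎

## 7. Global shape: Theorem B

In Section 5, take $b_{j,0}=1$ for every $j$, and all other $b_{j,h}=0$. Put $f(x)=\sum_j\varphi(x-x_j)$. By (6) and Lemma 6, uniformly in $k$,
$$\frac{\sigma^{d+1}}{T}\,\Delta^dW_k=f^{(d)}\left(\frac{k-c}{\sigma}\right)+o(1)\qquad(d=0,1,2).\tag{10}$$

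### Proof of (b)

For large $D$, the convolution $\int\psi(y)\,D\varphi(D(x-y))\,dy$ is uniformly within $\varepsilon/3$ of $\psi(x)$. Riemann sums approximate this integral uniformly in $x$. Approximate their weights by positive rationals with a common denominator $a$, and repeat each centre according to its numerator. This gives a list $x_1,\dots,x_s$ with
$$\sup_x\bigl|a^{-1}f(Dx)-\psi(x)\bigr|<2\varepsilon/3.$$
Now (10) with $d=0$ proves the claim for large $\sigma$, with $\alpha=\sigma/(aT)$ and $S=D\sigma$. ∎

### Proof of (a)

Take $s=m$ and $x_j=jD$, where $D$ is a large constant.

At distance at least $2$ from every $x_j$ we have $f''>0$. On $[-2,2]$, each function $f(x_j+\cdot)$ tends to $\varphi$ in $C^2$ as $D\to\infty$. So we can fix $D$ such that all critical points of $f$ are nondegenerate and exactly $m$ of them are local maxima. They all lie in $[x_1,x_m]$, so there are finitely many.

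Put $C=(3m+2)\kappa+1$, which exceeds $x_m$.

**The window $|k-c|\le C\sigma$.** Choose small disjoint closed intervals around the critical points on which $f''$ does not vanish. Let $\sigma$ be large and apply (10). When $(k-c)/\sigma$ lies outside these intervals, $\Delta W_k$ has the sign of $f'$. Within each interval, $\Delta W_k$ is strictly monotone in $k$.

The window therefore contains exactly $m$ peaks. The sequence is strictly increasing at its left end and strictly decreasing at its right end. It remains to prove monotonicity outside the window.

**The tails.** Let $Y\in[0,r_0]$ be the rank of a uniformly random flat of $G_0$. Since $\nu\le3mn$, inequality (2) shows that the event
$$\mathcal E=\bigl\{|Y+L/2-c|\le(C-1)\sigma\bigr\}$$
has probability at least $1-e^{-\sqrt n}$.

Put $\beta(j)=2^{-L}\binom{L}{L/2+j}$. This function is even, and nonincreasing for $j\ge0$. We have
$$\frac{W_k}{W_G(1)}=\mathbb E\,\beta(k-L/2-Y).\tag{11}$$

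For $0\le j\le r_0$, the ratios of consecutive binomial coefficients give $\beta(j)\ge(1-4r_0/L)^{r_0}/(L+1)$. Since $r_0=o(L)$ and $r_0^2/L=O(\lambda^{20})$, it follows that
$$\beta(j)-\beta(j+1)=\beta(j)\,\frac{2j+1}{L/2+j+1}\ge e^{-O(\lambda^{20})}.\tag{12}$$

Let $k\ge c+C\sigma$. If $k-L/2\ge r_0$, the argument of $\beta$ in (11) is always nonnegative, so $W_k\ge W_{k+1}$. Otherwise, on $\mathcal E$ the argument lies in $[0,r_0]$. Then (12) gives, for large $\sigma$,
$$\frac{W_k-W_{k+1}}{W_G(1)}\ge\frac12e^{-O(\lambda^{20})}-e^{-\sqrt n}>0.$$

Now let $k\le c-C\sigma$. If $k\le L/2$, the argument in (11) is always nonpositive, so $W_k\ge W_{k-1}$. Otherwise, on $\mathcal E$ it lies in $[-r_0,0]$, and the same estimate gives $W_k>W_{k-1}$.

There are thus no peaks outside the window, and $G$ has exactly $m$ peaks. ∎

## 8. What remains open

The graphs above are large, and Lemma 3 chooses them probabilistically. I have not tried to find a small counterexample. The proofs do not decide Rota's conjecture for planar graphs, chordal graphs or cographic matroids.
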